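\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}{\par\noindent\emph{Proof}: }{\hfill$\Box$\par\medskip}

\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lft}{\mathrm{left}}
\newcommand{\rgt}{\mathrm{right}}
\newcommand{\sht}{\mathrm{short}}
\newcommand{\bag}{\mathit{bag}}
\newcommand{\lo}{\mathit{lo}}
\newcommand{\hi}{\mathit{hi}}
\newcommand{\sur}{\mathit{sur}}
\newcommand{\dfc}{\mathit{def}}
\newcommand{\upo}{\mathit{up}}
\newcommand{\dno}{\mathit{down}}

\begin{document}

\title{Dynamic Planar Point Location with Sub-Logarithmic Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper presents a fully dynamic data structure for planar point location, i.e., for vertical ray shooting among $n$ non-crossing segments of arbitrary slopes. If the coordinates are integers bounded by a polynomial in $n$, segments can be inserted and deleted in $O(\log^{1/2+\eps}n)$ expected amortized time on the word RAM. A query takes $O(\log n/\log\log n)$ expected time, which is optimal, and the expected space is $O(n\log^{1/2+\eps}n)$. The best previous bound was $O(\log n)$ for both updates and queries. Bounds like ours were known only for horizontal segments.

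The same structure reports the $k$ segments that intersect a vertical query segment in $O(\log n/\log\log n+k)$ expected time.
\end{abstract}

\section{Introduction}
In the dynamic planar point location problem, a set $S$ of at most $n$ non-crossing line segments changes by insertions and deletions. A query specifies a point $q$ and asks for the first segment hit by the upward vertical ray from $q$. If $S$ is the edge set of a planar subdivision, this segment bounds the face that contains $q$. We show that, for polynomially bounded integer coordinates, an update can be performed in roughly $\sqrt{\log n}$ time while queries are answered in optimal time.

{\bf Previous Work.}
For segments of arbitrary slopes, a long line of research has aimed at logarithmic time per operation. Cheng and Janardan~\cite{CJ92} obtained $O(\log^2n)$ query time with $O(\log n)$ update time. The structure of Baumgarten et al.~\cite{BJM94} needs $O(\log n\log\log n)$ time for a query or an insertion and $O(\log^2n)$ time for a deletion. Arge et al.~\cite{ABG06} reached $O(\log n)$ query time with polylogarithmic updates. Chan and Nekrich~\cite{CN15} gave several trade-offs, among them $O(\log n(\log\log n)^2)$ query time with $O(\log n\log\log n)$ update time. Finally, Nekrich~\cite{N21} achieved $O(\log n)$ time for all operations. All these structures use linear space.

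On the word RAM one can hope for more. Chan and P\u{a}tra\c{s}cu~\cite{CP09} showed that \emph{static} point location on a $U\times U$ grid takes $O(\min\{\log n/\log\log n,\sqrt{\log U/\log\log U}\})$ time. For a dynamic set of \emph{horizontal} segments, the logarithmic bounds of Giyora and Kaplan~\cite{GK09} and Blelloch~\cite{B08} were improved in two steps. Nekrich~\cite{N10} reduced the query time to $O(\log n/\log\log n)$ at the price of $O(\log^{1+\eps}n)$ update time. Chan and Tsakalidis~\cite{CT18} then obtained the same query time, in expectation, with $O(\log^{1/2+\eps}n)$ amortized update time, provided that the $x$-coordinates are polynomially bounded integers. Sub-logarithmic time is also possible for local changes to a set of fat regions~\cite{LSS13}.

The methods for horizontal segments rely on the fact that all segments are ordered by their $y$-coordinates. Arbitrary segments have no such fixed order, since one insertion can force the relative position of many segments that were incomparable before. To our knowledge, no published structure for the general problem combines $o(\log n)$ update time with polylogarithmic query time, even for polynomially bounded coordinates.

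{\bf Our Result.}
We obtain the bounds of Chan and Tsakalidis for segments of arbitrary slopes. If the endpoints lie on a $U\times U$ grid, our structure is updated in $O(\log^{1/2+\eps}U)$ expected amortized time and answers a query in $O(\log U/\log\log U)$ expected time. Its answers are always correct.

For $U=n^{O(1)}$ this improves the update time of~\cite{N21} almost quadratically and the query time by a factor of $\log\log n$. The query time matches the $\Omega(\log n/\log\log n)$ lower bound of Alstrup et al.~\cite{AHR98}, which holds for polylogarithmic update time and word size\footnote{Their bound is for deciding whether a leaf of a complete tree has a marked ancestor. To obtain a point location problem, represent a marked node of height $i$ by a horizontal segment at ordinate $i$ that extends over its leaves.}. A smaller exponent in our update time would improve on~\cite{CT18} for horizontal segments on the grid.

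In contrast to~\cite{N21}, we use bounded integer coordinates, randomization, and $O(n\log^{1/2+\eps}n)$ space. As in~\cite{CT18}, a query returns an edge. If faces have bounded size, as in a triangulation, their names can be stored with the edges. Maintaining the names of large faces under splits and merges is a separate problem, and its cost is not included in our bounds.

{\bf Overview.}
Section~\ref{sec:simple} gives a simple structure with the desired query time and $O(\log^{1+\eps}U)$ update time. As in the stabbing structure of Nekrich~\cite{N11}, a query follows one path in a segment tree whose degree $P$ is a small power of the logarithm, and it may spend only constant time per node. Our main idea is to store a segment in a node only if it extends \emph{far beyond} the slab of that node on both sides. Non-crossing segments of this kind are almost parallel inside the slab. A constant number of one-dimensional range queries then either finish the node or reduce, by a factor of $\Omega(P)$, the gap between the best known segments below and above $q$. Such reductions can occur only $O(\log_PU)$ times on the whole path. Charging search steps to bits of precision is an idea from~\cite{CP09}, and Demaine and P\u{a}tra\c{s}cu~\cite{DP07} let such charges telescope along a path.

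The simple structure does not use fractional cascading, so its nodes are independent of each other and can be thinned out. We do this in section~\ref{sec:sparse}. The tree is cut into $O(\sqrt{\log U})$ bands, following the two-tier designs for orthogonal problems~\cite{M06,W14,CT17,CT18}. In all but $O(1)$ bands, the relevant parts of a segment cross fixed vertical lines, and along such a line the order of segments is well defined. There we keep only a random sample in the tree. Its role is to convert the query into an \emph{orthogonal} range reporting query with small expected output. Updates are analyzed in section~\ref{sec:updates}, and section~\ref{sec:report} extends the result to segment intersection queries.

We need two auxiliary structures, stated in Propositions~\ref{prop:oned} and~\ref{prop:narrow}. Both are variants of known orthogonal structures. Appendix~A proves them in the exact form that we use.

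\section{A Simple Structure with Fast Queries}
\label{sec:simple}
{\bf Conventions.}
Endpoints and query points belong to $\{0,\ldots,U-1\}^2$. The relative interiors of the segments are pairwise disjoint, but an endpoint may lie on other segments. We use a word RAM with $\Omega(\log U)$-bit words, multiplication, and division. Expectations refer to the random choices of the structure, for any fixed sequence of operations that starts with $S=\emptyset$.

Fix a constant $0<\eps\le 1/2$. Let $L=\lceil\log_2U\rceil$ and let $P$ be the power of two with $L^{\eps/5}\le P<2L^{\eps/5}$. We may assume that $P\ge 64$, since otherwise $U$ is bounded by a constant. All numbers below are integers or fractions of $O(L)$ bits. Hence arithmetic, rounding, and finding the most significant bit~\cite{FW93} take $O(1)$ time.

We use two standard linear-space structures for $O(L)$-bit keys. A \emph{hash table} has $O(1)$ worst-case look-up time and $O(1)$ expected amortized update time~\cite{DKM94}. A \emph{predecessor structure} has $O(\log L)$ query time and $O(\log L)$ expected amortized update time~\cite{MN90}; it also keeps its keys in a sorted doubly linked list.

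Degenerate answers are handled separately. One predecessor structure holds all endpoints in lexicographic order, with ties broken by the other endpoint of the segment. It finds the first endpoint on the query ray. A second one holds the vertical segments, ordered by their lower endpoints, and detects whether $q$ lies in the interior of one of them. The \emph{span} of a non-vertical segment is its open projection on the $x$-axis. It remains to find the lowest segment on or above $q=(q_x,q_y)$ among those whose spans contain $q_x$. From now on we ignore vertical segments.

We add two \emph{sentinels}, the lines $y=-1$ and $y=U$, whose span is $\mathbb{R}$. Then we apply the map $(x,y)\mapsto(P^2x,\,M(y+1))$, where $M=P\cdot(P^2U)^2$, to all segments, sentinels, and query points. We write $t(x)$ for the height of a segment $t$ at abscissa $x$ in the new coordinates. At an integer abscissa, every height is $M$ times a fraction with denominator at most $P^2U$. Therefore
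\begin{equation}\label{eq:sep}
|t(x)-t'(x)|\ge P\quad\text{if $t\ne t'$ and the integer $x$ lies in the spans of $t$ and $t'$.}
\end{equation}
Moreover, $t(x)-t'(x)$ has the same sign at all points common to the two spans.

{\bf Base Tree.}
The base tree $\cT$ is a complete $P$-ary tree of height $H=O(L/\log P)$, where $P^H\ge P^2U$. It never changes and is not stored explicitly. Leaves are on level $0$. A node $v$ on level $j$ has the \emph{range} $[x_v,x_v+P^j)$, where $x_v$ is a multiple of $P^j$, and the root has the range $[0,P^H)$. The \emph{window} of $v$ is the closed interval
\[
W(v)=[\,x_v-P^{j+1},\;x_v+P^j+P^{j+1}\,].
\]
A segment \emph{covers} $v$ if its span contains $W(v)$. The window of a node contains the windows of its children, so a segment that covers $v$ covers all descendants of $v$. Only the sentinels cover the root. For every other node $v$, let $S(v)$ be the set of segments that cover $v$ but not its parent.

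The \emph{search path} of $q$ consists of the nodes whose ranges contain $q_x$. Its leaf has the window $[q_x-P,q_x+P+1]$. Since $q_x$ and the abscissae of all endpoints are multiples of $P^2$, a segment covers this leaf if and only if its span contains $q_x$. Every such segment of $S$ belongs to exactly one set $S(v)$ on the search path.

If $t\in S(v)$, then an end of the span of $t$ lies in the window of the parent of $v$. A number lies in at most $2P+2$ windows of one level. Thus $t$ belongs to $O(P^2)$ sets $S(v)$ on each level, and these sets can be listed in $O(P^2)$ time.

The next lemma is the reason for using wide windows.
\begin{lemma}\label{lem:parallel}
Suppose that $t$ and $t'$ cover $v$, and let $\Delta(x)=t(x)-t'(x)$. For every $x$ in the range of $v$ there is a number $c\in[1-1/P,\,1+1/P]$ such that $\Delta(x_v)=c\,\Delta(x)$.
\end{lemma}
\begin{proof}
We may assume that $t\ne t'$. Let $j$ be the level of $v$. The linear function $\Delta$ has no zero in $W(v)$, and $W(v)$ contains $[x-P^{j+1},x+P^{j+1}]$. Hence the slope of $\Delta$ is at most $|\Delta(x)|/P^{j+1}$ in absolute value. Since $|x-x_v|\le P^j$, we get $|\Delta(x_v)-\Delta(x)|\le|\Delta(x)|/P$.
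\end{proof}

{\bf Structures in the Nodes.}
The \emph{key} in $v$ of a segment $t$ that covers $v$ is $\lfloor t(x_v)\rfloor$. By~(\ref{eq:sep}), keys are distinct and their order is the vertical order of the segments. All keys lie in $[0,2^m)$ for some $m=O(L)$ with $2^m>M(U+1)$. We store the keys of each non-empty set $S(v)$, with pointers to their segments, in the following structure. These structures are reached through a hash table indexed by $v$.

\begin{proposition}\label{prop:oned}
A set $Y$ of integers in $[0,2^m)$, $m=O(L)$, can be maintained in $O(P|Y|)$ words with $O(P)$ expected amortized update time, so that the following queries are supported.
\begin{itemize}
\item[(a)] Given a power of two $g\le 2^m$ and integers $a<b\le a+P$, find the minimum and the maximum of $Y\cap[ag,bg)$, if they exist, in $O(1)$ time.
\item[(b)] Report the $k$ elements of $Y$ in an arbitrary interval in $O(1+k)$ time.
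\end{itemize}
\end{proposition}

{\bf Searching in One Node.}
Fix the query point $q$ and consider only segments whose spans contain $q_x$. We call $t$ \emph{upper} if $t(q_x)\ge q_y$ and \emph{lower} otherwise. A \emph{bracket} is a pair $\beta=(s^-,s^+)$ of a lower and an upper segment; sentinels are allowed. Its \emph{width} is $|\beta|=s^+(q_x)-s^-(q_x)$, so $P\le|\beta|\le M(U+1)$. A segment $t$ is \emph{inside} $\beta$ if $s^-(q_x)<t(q_x)<s^+(q_x)$.

To \emph{offer} $t$ to $\beta$ means the following. If $t$ is inside $\beta$, it replaces $s^-$ or $s^+$, depending on whether it is lower or upper. Otherwise nothing happens. We denote by $\beta[A]$ the bracket obtained by offering all segments of a set $A$ to $\beta$. It does not depend on the order of the offers.

\begin{lemma}\label{lem:node}
Let $v$ be a node on the search path. Let $A$ be a set of segments that cover $v$, with keys stored as in Proposition~\ref{prop:oned}, and let $\beta$ be a bracket whose two segments cover $v$. Then $\beta[A]$ can be found in $O(1+\log_P(|\beta|/|\beta[A]|))$ time.
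\end{lemma}
\begin{proof}
We work in rounds of constant time. Let $(s^-,s^+)$ be the bracket at the start of a round, let $d$ be its width, and let $g\ge1$ be the power of two with $d/P\le g<2d/P$. Put
\[
e=q_y-s^-(q_x)\in(0,d],\qquad y^*=s^-(x_v)+e .
\]
Thus $y^*$ is the height that $q$ reaches if we slide it parallel to $s^-$ up to the line $x=x_v$.

For $t\in A$ let $\Delta=t-s^-$. By Lemma~\ref{lem:parallel}, $t(x_v)-y^*=c\,\Delta(q_x)-e$ for some $c$ with $|c-1|\le1/P$. Since $e/P\le d/P\le g$, this has three consequences.
\begin{itemize}
\item[(i)] If $t$ is upper, then $\Delta(q_x)\ge e$, and so $t(x_v)\ge y^*-g$.
\item[(ii)] If $t$ is lower, then $\Delta(q_x)<e$, and so $t(x_v)<y^*+g$.
\item[(iii)] If $t$ is inside the bracket, then $0<\Delta(q_x)<d$, and so $y^*-Pg<t(x_v)<y^*+(P+1)g$.
\end{itemize}
Let $a=\lfloor y^*/g\rfloor$. Let $A^-$, $A^0$, and $A^+$ be the sets of segments of $A$ with keys in
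\[
[(a-P)g,\,(a-1)g),\qquad[(a-1)g,\,(a+2)g),\qquad[(a+2)g,\,(a+P+2)g)
\]
respectively. These intervals have integer ends, so such an interval contains the key of $t$ if and only if it contains $t(x_v)$. By~(i), all segments of $A^-$ are lower. By~(ii), all segments of $A^+$ are upper. By~(iii), every segment of $A$ inside the bracket belongs to one of the three sets.

Using Proposition~\ref{prop:oned}(a), we find the highest segment of $A^-$, the lowest segment of $A^+$, and the lowest and highest segments $t_1$ and $t_2$ of $A^0$. We offer those that exist. After this, no segment of $A^-\cup A^+$ is inside the bracket. If $A^0$ is empty, or $t_1$ is upper, or $t_2$ is lower, then no segment of $A^0$ is inside the bracket either. In that case the bracket equals $\beta[A]$ and we stop.

Otherwise $t_1$ is lower and $t_2$ is upper, and we start another round. By Lemma~\ref{lem:parallel}, the new width is at most
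\[
t_2(q_x)-t_1(q_x)\le\frac{3g}{1-1/P}<4g<\frac{8d}{P}\le\frac{d}{\sqrt P}.
\]
The width never falls below $|\beta[A]|$. Hence there are at most $1+2\log_P(|\beta|/|\beta[A]|)$ rounds.
\end{proof}

{\bf Cost of the Operations.}
A query starts with the bracket formed by the sentinels and descends along the search path. In each node $v$ below the root it replaces $\beta$ by $\beta[S(v)]$. Lemma~\ref{lem:node} applies because the segments found in the ancestors of $v$ cover $v$. The upper segment of the final bracket is the one we are looking for; if it is the sentinel, there is none. The logarithms in Lemma~\ref{lem:node} telescope, so the total time is
\[
O\bigl(H+\log_P(M(U+1))\bigr)=O(L/\log L).
\]

An update changes $O(HP^2)$ sets $S(v)$ and takes $O(HP^3)=O(L^{1+\eps})$ expected amortized time. The factor $H$ is the obstacle. We now show that a typical segment has to be stored on only $O(\sqrt L)$ levels.

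\section{Sparse Representation}
\label{sec:sparse}
{\bf Bands.}
Let $h=\Theta(\sqrt L/\log P)$ be a power of two, and choose $H$ to be a multiple of $h$. Then $H/h=O(\sqrt L)$. A node is \emph{major} if its level is a multiple of $h$. The \emph{band} of an internal major node $V$ consists of its descendants at distances $1,\ldots,h$. Every node other than the root lies in exactly one band.

Let $V$ be an internal major node with $W(V)=[X,X']$. Consider a segment $t$ whose span $(l,r)$ meets $W(V)$ but does not contain it. Then $t$ has exactly one of three \emph{types} at $V$:
\begin{itemize}
\item $t$ is \emph{left} if $l<X<r\le X'$;
\item $t$ is \emph{right} if $X\le l<X'<r$;
\item $t$ is \emph{short} if $X\le l<r\le X'$.
\end{itemize}
If $v$ is in the band of $V$, then every segment of $S(v)$ has a type at $V$.

{\bf Sampled Sets.}
When a segment is inserted into $S$, we \emph{mark} it with probability $1/h$, independently of everything else. For a node $v$ in the band of $V$, we no longer store $S(v)$. We store three subsets of it instead, each as in Proposition~\ref{prop:oned}. The set $S_{\sht}(v)$ contains all segments of $S(v)$ that are short at $V$. The sets $S_{\lft}(v)$ and $S_{\rgt}(v)$ contain the \emph{marked} segments of $S(v)$ that are left and right at $V$ respectively.

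{\bf Narrow Grids.}
The remaining segments are represented only in major nodes. Let $V$ be on level $j$. All segments that are left at $V$ cross the line $x=X$. For the purposes of this band, their right ends matter only up to a multiple of $P^{j-h}$. We represent every left segment $t$ with span $(l,r)$, marked or not, by the point
\[
(y_t,z_t)=\bigl(\lfloor t(X)\rfloor,\ \lceil(r-X)/P^{j-h}\rceil\bigr).
\]
The values $y_t$ are distinct by~(\ref{eq:sep}). The values $z_t$ are smaller than $Z=4P^{h+1}=2^{O(\sqrt L)}$. We keep these points, with pointers to their segments, in a structure $N_{\lft}(V)$ of the following kind.

\begin{proposition}\label{prop:narrow}
Let $m=O(L)$ and $Z=2^{O(\sqrt L)}$. A set of integer points $(y,z)\in[0,2^m)\times[0,Z)$ with distinct $y$-coordinates can be maintained in $O(P)$ words per point with $O(P^4)$ expected amortized update time, so that the $k$ points in a range $[y_1,y_2]\times[z_0,\infty)$ can be reported in $O(h+k)$ time.
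\end{proposition}

The structure $N_{\rgt}(V)$ is symmetric. It represents a right segment by $\lfloor t(X')\rfloor$ and $\lceil(X'-l)/P^{j-h}\rceil$.

\begin{lemma}\label{lem:wall}
Let $V$ and $V'$ be consecutive major nodes on the search path, with $V'$ below $V$. Let each of $s_1$ and $s_2$ be a segment that covers $V$, or a segment that is left at $V$ and covers $V'$. Then the $k$ segments $t$ that are left at $V$, cover $V'$, and satisfy $s_1(q_x)<t(q_x)<s_2(q_x)$ can be reported in $O(h+k)$ time. The same holds with ``right'' in place of ``left''.
\end{lemma}
\begin{proof}
Both $X$ and the right end of $W(V')$ are multiples of $P^{j-h}$. So this end equals $X+zP^{j-h}$ for an integer $z$. A left segment $t$ with span $(l,r)$ covers $V'$ if and only if $r>X+zP^{j-h}$, that is, if and only if $z_t\ge z+1$.

For such a segment $t$, the spans of $t$, $s_1$, and $s_2$ all contain both $X$ and $q_x$. Their vertical order is therefore the same at these two abscissae. By~(\ref{eq:sep}), the condition $s_1(q_x)<t(q_x)<s_2(q_x)$ is equivalent to $\lfloor s_1(X)\rfloor<y_t<\lfloor s_2(X)\rfloor$. Hence one query to $N_{\lft}(V)$ suffices. The argument for right segments is the mirror image.
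\end{proof}

{\bf Answering a Query.}
We visit the major nodes of the search path from the top down and keep the following invariant. On arrival at $V$, we know the bracket $\beta_V$ formed by the highest lower segment and the lowest upper segment that cover $V$. At the root these are the sentinels. At the leaf, the upper segment of $\beta_V$ is the answer.

Let $V'$ be the next major node after $V$, and let $v_1,\ldots,v_h=V'$ be the nodes of the search path in the band of $V$. For a type $\tau$, let $A_\tau$ be the set of segments that have type $\tau$ at $V$ and cover $V'$. The three sets $A_\tau$ partition $S(v_1)\cup\dots\cup S(v_h)$. We compute $\beta_{V'}$ in three steps.
\begin{enumerate}
\item For each type $\tau$ separately, start from $\beta_V$ and apply Lemma~\ref{lem:node} to $S_\tau(v_1),\ldots,S_\tau(v_h)$ in this order. Call the result $\gamma_\tau$.
\item For $\tau\in\{\lft,\rgt\}$, use Lemma~\ref{lem:wall} to report all segments of $A_\tau$ inside $\gamma_\tau$. Offer them to $\gamma_\tau$ and call the result $\gamma'_\tau$.
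\item Offer the six segments of $\gamma_{\sht}$, $\gamma'_{\lft}$, and $\gamma'_{\rgt}$ to $\beta_V$.
\end{enumerate}

When step~1 reaches $v_i$, both segments of the current bracket cover the parent of $v_i$, so Lemma~\ref{lem:node} applies. We obtain $\gamma_{\sht}=\beta_V[A_{\sht}]$. For the other two types, $\gamma_\tau$ is the result of offering the marked segments of $A_\tau$ to $\beta_V$. Because the types are processed separately, each segment of $\gamma_\tau$ either covers $V$ or belongs to $A_\tau$. This is what Lemma~\ref{lem:wall} requires. Step~2 therefore yields $\gamma'_\tau=\beta_V[A_\tau]$, and step~3 yields $\beta_{V'}$.

We turn to the running time. Since $|\gamma_\tau|\ge|\beta_{V'}|$, the bounds of Lemma~\ref{lem:node} in step~1 add up to $O(h+\log_P(|\beta_V|/|\beta_{V'}|))$.

For step~2, observe that $\beta_V$ and $A_\tau$ are determined by $S$ and $q$ and do not depend on the marks. List the upper segments of $A_\tau$ inside $\beta_V$ from the bottom up. Those inside $\gamma_\tau$ are exactly the ones that precede the first marked segment of the list, or all of them if none is marked. Their expected number is at most $\sum_{i\ge1}(1-1/h)^i<h$. The same bound holds for the lower segments. Thus step~2 takes $O(h)$ expected time.

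Summing over the $H/h$ bands on the search path, we get an expected query time of $O(H+\log_P(M(U+1)))=O(L/\log L)$. Together with the analysis of updates and space in section~\ref{sec:updates}, this proves our main result.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, a set of $n$ non-crossing segments with endpoints on a $U\times U$ grid can be maintained so that a vertical ray shooting query takes $O(\log U/\log\log U)$ expected time, and an insertion or a deletion takes $O(\log^{1/2+\eps}U)$ expected amortized time. The structure uses $O(n\log^{1/2+\eps}U)$ words in expectation, plus tables that do not depend on the segments and are built once in $U^{o(1)}$ time and space.

In particular, for $U=n^{O(1)}$ the query time is $O(\log n/\log\log n)$, the update time is $O(\log^{1/2+\eps}n)$, and the total space is $O(n\log^{1/2+\eps}n)$.
\end{theorem}

\section{Updates and Space Usage}
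\label{sec:updates}
Whether a segment $t$ is stored in a given secondary structure depends only on its span and its mark. Its key there depends only on $t$ and the node. To insert $t$, we draw its mark, record the mark in a hash table, and insert $t$ into all structures that must contain it. To delete $t$, we look up its mark and remove $t$ from the same structures. No other segment is moved, and $\cT$ needs no re-balancing. A secondary structure is created with its first element and discarded when it becomes empty. It remains to count the structures that contain $t$.

{\bf Sets of Short Segments.}
Let $\ell$ be the length of the span of $t$. Suppose that $t\in S_{\sht}(v)$ for a node $v$ on level $j$. Since $t$ covers $v$, we have $\ell>(2P+1)P^j$. Since $t$ is short at a node of level at most $j+h$, we have $\ell\le(2P+1)P^{j+h}$. At most $h$ values of $j$ satisfy both inequalities. They are consecutive and can be located by binary search in $O(\log L)$ time. On each of these levels we update $O(P^2)$ sets at a cost of $O(P)$ each. The total is $O(hP^3)$.

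{\bf Sets of Marked Segments.}
An unmarked segment belongs to no set $S_{\lft}(v)$ or $S_{\rgt}(v)$, and we spend no time on these sets. For a marked segment we examine all $H$ levels, at a cost of $O(HP^3)$. The expected cost is $O(HP^3/h)=O(\sqrt L\,P^3)$.

{\bf Narrow Grids.}
If $t$ is left or right at $V$, then $W(V)$ contains an end of the span of $t$. There are $O(P)$ such nodes on each of the $H/h$ levels of internal major nodes. By Proposition~\ref{prop:narrow}, updating their structures costs $O(\sqrt L\,P^5)$ in total.

\medskip
Once the marks are fixed, every secondary structure receives a fixed sequence of updates, so its amortized bound applies. The two predecessor structures for degenerate answers add $O(\log L)$. Hence the expected amortized update time is $O(\sqrt L\,P^5)=O(L^{1/2+\eps})$.

The same counts show that a segment is stored in $O(\sqrt L\,P^2)$ secondary structures in expectation. It occupies $O(P)$ words in each of them, which gives the space bound. The tables are described in Appendix~A. This completes the proof of Theorem~\ref{thm:main}.

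\section{Segment Intersection Queries}
\label{sec:report}
Without any change, our structure can also list the segments that meet a vertical query segment.
\begin{theorem}\label{thm:report}
The structure of Theorem~\ref{thm:main} reports the $k$ segments that intersect a vertical segment with endpoints on the grid in $O(\log U/\log\log U+k)$ expected time.
\end{theorem}
\begin{proof}
Let $q$ be the lower endpoint of the query segment. The two predecessor structures of section~\ref{sec:simple} report, in $O(\log L+k)$ time, all segments with an endpoint on the query segment, and the vertical segment with $q$ in its interior if there is one. Every other segment that we must report has $q_x$ in its span.

Let $p$ be the point one unit above the upper endpoint of the query segment, in the scaled coordinates. The argument for~(\ref{eq:sep}) shows that a height $t(q_x)$ either equals the ordinate of that endpoint or differs from it by at least $P$. Hence we must report the segments that are upper for $q$ and lower for $p$.

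The points $q$ and $p$ have the same search path. We run the procedure of section~\ref{sec:sparse} for both of them in lockstep; it works for any integer ordinate strictly between the sentinels. Suppose that $(s^-,s^+)$ is a bracket for $q$, that $(r^-,r^+)$ is a bracket for $p$, and that no segment of a set $A$ is inside either bracket. Then a segment $t\in A$ must be reported if and only if
\begin{equation}\label{eq:between}
s^-(q_x)<t(q_x)<r^+(q_x).
\end{equation}

For $A=S_{\sht}(v_i)$ we have two such brackets immediately after step~1 has processed this set. Their segments cover $v_i$. So~(\ref{eq:between}) says that the key of $t$ in $v_i$ lies strictly between the keys of $s^-$ and $r^+$, and we apply Proposition~\ref{prop:oned}(b). For $A=A_{\lft}$ and $A=A_{\rgt}$ we have two such brackets after step~2, and we apply Lemma~\ref{lem:wall} with $s_1=s^-$ and $s_2=r^+$.

Over the whole search path, these sets $A$ partition the segments whose spans contain $q_x$. The additional time is $O(h)$ per band plus $O(1)$ per reported segment. A segment with an endpoint on the query segment may be found twice; such repetitions are removed by flagging the segments already reported.
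\end{proof}

\begin{thebibliography}{99}
\bibitem{AH97} S.~Albers, T.~Hagerup. Improved parallel integer sorting without concurrent writing. \emph{Information and Computation} 136, 1997.
\bibitem{AHR98} S.~Alstrup, T.~Husfeldt, T.~Rauhe. Marked ancestor problems. \emph{Proc.\ FOCS}, 1998.
\bibitem{ABG06} L.~Arge, G.~S.~Brodal, L.~Georgiadis. Improved dynamic planar point location. \emph{Proc.\ FOCS}, 2006.
\bibitem{BJM94} H.~Baumgarten, H.~Jung, K.~Mehlhorn. Dynamic point location in general subdivisions. \emph{J.~Algorithms} 17, 1994.
\bibitem{BCD02} M.~A.~Bender, R.~Cole, E.~D.~Demaine, M.~Farach-Colton, J.~Zito. Two simplified algorithms for maintaining order in a list. \emph{Proc.\ ESA}, 2002.
\bibitem{B08} G.~E.~Blelloch. Space-efficient dynamic orthogonal point location, segment intersection, and range reporting. \emph{Proc.\ SODA}, 2008.
\bibitem{Br16} G.~S.~Brodal. External memory three-sided range reporting and top-$k$ queries with sublogarithmic updates. \emph{Proc.\ STACS}, 2016. arXiv:1509.08240.
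\bibitem{CN15} T.~M.~Chan, Y.~Nekrich. Towards an optimal method for dynamic planar point location. \emph{Proc.\ FOCS}, 2015.
\bibitem{CP09} T.~M.~Chan, M.~P\u{a}tra\c{s}cu. Transdichotomous results in computational geometry, I: Point location in sublogarithmic time. \emph{SIAM J.~Computing} 39, 2009.
\bibitem{CT17} T.~M.~Chan, K.~Tsakalidis. Dynamic orthogonal range searching on the RAM, revisited. \emph{J.~Computational Geometry} 9(2), 2018.
\bibitem{CT18} T.~M.~Chan, K.~Tsakalidis. Dynamic planar orthogonal point location in sublogarithmic time. \emph{Proc.\ SoCG}, 2018.
\bibitem{CJ92} S.~W.~Cheng, R.~Janardan. New results on dynamic planar point location. \emph{SIAM J.~Computing} 21, 1992.
\bibitem{DP07} E.~D.~Demaine, M.~P\u{a}tra\c{s}cu. Tight bounds for dynamic convex hull queries (again). \emph{Proc.\ SoCG}, 2007.
\bibitem{DKM94} M.~Dietzfelbinger, A.~Karlin, K.~Mehlhorn, F.~Meyer auf der Heide, H.~Rohnert, R.~E.~Tarjan. Dynamic perfect hashing: upper and lower bounds. \emph{SIAM J.~Computing} 23, 1994.
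\bibitem{FW93} M.~L.~Fredman, D.~E.~Willard. Surpassing the information theoretic bound with fusion trees. \emph{J.~Computer and System Sciences} 47, 1993.
\bibitem{GK09} Y.~Giyora, H.~Kaplan. Optimal dynamic vertical ray shooting in rectilinear planar subdivisions. \emph{ACM Transactions on Algorithms} 5, 2009.
\bibitem{LSS13} M.~L\"offler, J.~A.~Simons, D.~Strash. Dynamic planar point location with sub-logarithmic local updates. \emph{Proc.\ WADS}, 2013.
\bibitem{McC85} E.~M.~McCreight. Priority search trees. \emph{SIAM J.~Computing} 14, 1985.
\bibitem{MN90} K.~Mehlhorn, S.~N\"aher. Bounded ordered dictionaries in $O(\log\log N)$ time and $O(n)$ space. \emph{Information Processing Letters} 35, 1990.
\bibitem{M06} C.~W.~Mortensen. Fully dynamic orthogonal range reporting on RAM. \emph{SIAM J.~Computing} 35, 2006.
\bibitem{MPP05} C.~W.~Mortensen, R.~Pagh, M.~P\u{a}tra\c{s}cu. On dynamic range reporting in one dimension. \emph{Proc.\ STOC}, 2005.
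\bibitem{N10} Y.~Nekrich. Searching in dynamic catalogs on a tree. arXiv:1007.3415, 2010.
\bibitem{N11} Y.~Nekrich. A dynamic stabbing-max data structure with sub-logarithmic query time. \emph{Proc.\ ISAAC}, 2011.
\bibitem{N21} Y.~Nekrich. Dynamic planar point location in optimal time. \emph{Proc.\ STOC}, 2021.
\bibitem{W14} B.~T.~Wilkinson. Amortized bounds for dynamic orthogonal range reporting. \emph{Proc.\ ESA}, 2014.
\end{thebibliography}

\newpage
\section*{Appendix A. Orthogonal Auxiliary Structures}
Here we prove Propositions~\ref{prop:oned} and~\ref{prop:narrow}. The first adapts the one-dimensional range reporting structure of Mortensen et al.~\cite{MPP05}. The second follows the approach to narrow grids in~\cite{M06,W14,CT17}. All query bounds in this appendix hold in the worst case.

{\bf Registration in Dyadic Intervals.}
A \emph{dyadic interval of order $i$} is an interval $[a2^i,(a+1)2^i)\subseteq[0,2^m)$, where $a$ is an integer. Storing the extreme elements of a set in every dyadic interval would cost $\Theta(L)$ per update. The following rule stores only some of them.

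\begin{lemma}\label{lem:register}
The elements of a set $Y\subseteq[0,2^m)$, $m=O(L)$, can be registered in dyadic intervals containing them so that the following holds.
\begin{itemize}
\item[(a)] Only the minimum and the maximum of $Y\cap I$ can be registered in $I$.
\item[(b)] Each element is registered $O(P)$ times. An update of $Y$ changes $O(P)$ registrations, and these can be computed in $O(P)$ time from the neighbors of the updated element.
\item[(c)] For every order $i$ there is a set $\upo(i)\subseteq[i,m]$ of $O(1)$ orders, independent of $Y$, with the following property. If $I$ has order $i$ and meets $Y$, then the minimum and the maximum of $Y\cap I$ are each registered in an interval $I'\supseteq I$ whose order is in $\upo(i)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $c=\lceil\log_P(m+1)\rceil=O(1)$. For $0\le i\le m$ define
\begin{align*}
\upo(i)&=\{\,P^r\lceil i/P^r\rceil : 0\le r<c\,\}\cap[0,m],\\
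\dno(i)&=\{\,j\in[0,i] : \text{$P^r$ divides $j$ and $i-j<P^{r+1}$ for some $0\le r<c$}\,\}.
\end{align*}
These sets have at most $c$ and $cP$ elements respectively.

We claim that $\upo(i)\cap\dno(i')\neq\emptyset$ whenever $i\le i'\le m$. Take the largest $r<c$ such that $[i,i']$ contains a multiple of $P^r$, and let $j$ be the smallest such multiple. Then $j\in\upo(i)$. If $r<c-1$, then $[i,i']$ contains no multiple of $P^{r+1}$, so $i'-j<P^{r+1}$. If $r=c-1$, then $i'-j\le m<P^{r+1}$. In both cases $j\in\dno(i')$.

For $y\in Y$, let $\lambda(y)$ be the largest order of a dyadic interval in which $y$ is the smallest element of $Y$. If $y$ has no predecessor, then $\lambda(y)=m$. Otherwise $\lambda(y)$ is the position of the most significant bit in which $y$ differs from its predecessor. We register $y$ in the intervals that contain it and have orders in $\dno(\lambda(y))$. We apply the symmetric rule for maxima.

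Property~(a) is immediate. Property~(b) holds because an update affects only the updated element and its two neighbors. If $y$ is the minimum of $Y$ in an interval of order $i$, then $i\le\lambda(y)$, and~(c) follows from the claim. The same argument applies to maxima.
\end{proof}

We will also use the following observation. For a range $[y_1,y_2]\subseteq[0,2^m)$, let $I_0$ and $I_1$ be the left and right halves of the smallest dyadic interval of positive order that contains it. Then
\begin{equation}\label{eq:halves}
\text{if $Y$ meets $[y_1,y_2]$, then $\max(Y\cap I_0)$ or $\min(Y\cap I_1)$ lies in $[y_1,y_2]$.}
\end{equation}
Indeed, the range is the union of a suffix of $I_0$ and a prefix of $I_1$, one of which may be empty.

{\bf Proof of Proposition~\ref{prop:oned}.}
We keep $Y$ in a predecessor structure and the registrations in a hash table indexed by intervals. The intervals of each order are divided into groups of $P$ consecutive intervals. For each group, a $P$-bit mask shows which of its intervals have a registered element. The non-zero masks are also kept in a hash table. Since $\log L=O(P)$, the space and update bounds follow from Lemma~\ref{lem:register}(b).

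For a query of type~(a), let $g=2^i$ and $R=[ag,bg)$. For each $j\in\upo(i)$, the range $R$ meets at most $P+1$ consecutive intervals of order $j$. From $O(1)$ masks we find the first two of them that have a registered element, and we collect the elements registered there. We return the smallest collected element that lies in $R$.

To see that this is correct, let $y=\min(Y\cap R)$. Then $y$ is the minimum of $Y$ in its interval of order $i$. So it is registered in an interval $I'$ of some order $j\in\upo(i)$. Among the intervals of order $j$ that meet $R$ and precede $I'$, all but the first are contained in $R$ and hence contain no element of $Y$. Thus $y$ is collected. The maximum is found symmetrically.

For a query of type~(b), we find one element of the range by~(\ref{eq:halves}) and two queries of type~(a). Then we walk along the sorted list in both directions. \hfill$\Box$

\medskip
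{\bf Points with Short Coordinates.}
We prove Proposition~\ref{prop:narrow} in three steps. In the first step both coordinates are short, so many points fit into a word. The structure is a buffered priority search tree, similar to that of Brodal~\cite{Br16}, with words in the role of disk blocks.

\begin{lemma}\label{lem:small}
Let $\kappa=O(\sqrt L)$. A set of points in $[0,2^\kappa)^2$ can be maintained in linear space with $O(P^3)$ expected amortized update time, so that the $k$ points in a range $[a_1,a_2]\times[z_0,\infty)$ can be reported in $O(h+k)$ time.
\end{lemma}
\begin{proof}
Round $\kappa$ up to a multiple of $\log_2P$. Consider the complete $P$-ary tree whose leaves are all points $(a,z)$ of the grid in lexicographic order. Its height is $\eta=2\kappa/\log_2P=O(h)$. The \emph{priority} of $(a,z)$ is $z2^\kappa+a+1$; priorities are distinct and positive. Let $B=\lceil\sqrt L/P^2\rceil$.

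Every node $u$ has a set $\bag(u)$ of points from its own leaves and a threshold $\theta(u)\ge0$. Initially all bags are empty and all thresholds are $0$. A point belongs to the represented set if and only if it occurs in an odd number of bags. To \emph{toggle} a point in a bag means to add it if it is absent and to remove it otherwise.

A point of $\bag(u)$ is \emph{high} if its priority exceeds $\theta(u)$ and \emph{low} otherwise. Let $\hi(u)$ and $\lo(u)$ be the numbers of high and low points. The \emph{surplus} and the \emph{deficit} of $u$ are
\[
\sur(u)=\lo(u)+\max(0,\hi(u)-3B),\qquad
\dfc(u)=\begin{cases}\max(0,3B-\hi(u))&\text{if }\theta(u)>0,\\ 0&\text{if }\theta(u)=0.\end{cases}
\]
Let $\psi(u)=\sur(u)+\dfc(u)$. A toggle in $\bag(u)$ changes $\psi(u)$ by at most $1$. Between operations every node $u$ satisfies two invariants.
\begin{itemize}
\item[(I1)] All points in the bags of proper descendants of $u$ have priority at most $\theta(u)$.
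\item[(I2)] $\sur(u)<B$ and $\dfc(u)<B$.
\end{itemize}
By~(I2), a node with $\theta(u)>0$ has more than $2B$ high points and fewer than $B$ low points. A node with $\theta(u)=0$ has no low points.

All copies of a point lie on one root-to-leaf path, and by~(I1) only the deepest copy can be high. A point with a high copy and no low copy belongs to the set. Since there are at most half as many low copies as high copies, the total number of copies is at most three times the size of the set.

\emph{Updates.} To insert or delete a point, we toggle it in the bag of the root and \emph{repair} the root. We repair a node $u$, all of whose proper descendants satisfy~(I2), as follows. While $u$ violates~(I2), we perform one of the two steps below and then repair each child of $u$. A leaf always has threshold $0$ and at most one point, so it never violates~(I2).

If $\sur(u)\ge B$, we \emph{push}. We remove the $B$ points of smallest priority from $\bag(u)$ and toggle each of them in the bag of the appropriate child. If one of their priorities exceeds $\theta(u)$, we raise $\theta(u)$ to the largest of them. This preserves~(I1). If any high point is removed, at least $3B$ high points remain. Hence $\sur(u)$ drops by $B$ and $\dfc(u)$ does not grow.

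Otherwise $\dfc(u)\ge B$, and we \emph{pull}. We remove the $B$ points of largest priority from the union of the bags of the children, or all these points if there are fewer than $B$. We toggle them in $\bag(u)$. We set $\theta(u)$ to the largest priority that remains in the bags of the children, or to $0$ if no point remains. A child with a positive threshold retains a high point, so~(I1) is preserved. The threshold of $u$ does not grow, and the priorities of all moved points exceed its new value.

A pull also decreases $\psi(u)$ by at least $B$. Let $\lo$ and $\hi$ denote the counts in $u$ before the pull. Then $\hi\le2B$ and $\psi(u)=\lo+3B-\hi$. Suppose first that $B$ points are moved. By~(I1), a moved point can cancel only a low point. Let $\mu$ be the number of cancellations, and let $\nu$ be the number of other low points that become high. The new value of $\psi(u)$ is at most
\[
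(\lo-\mu-\nu)+|\hi+(B-\mu)+\nu-3B|\ \le\ \lo+2B-\hi .
\]
Now suppose that fewer than $B$ points are moved. Then the new threshold is $0$ and the bag has at most $\lo+3B$ points. So the new value of $\psi(u)$ is at most $\lo\le\lo+2B-\hi$.

Both steps preserve the represented set and perform at most $B$ toggles in the children. Consider the potential $\Phi=\sum_u\mathrm{height}(u)\,\psi(u)$. Every step decreases $\Phi$ by at least $B$, and the initial toggle of an update increases it by at most $\eta$. Hence repairs terminate, and the amortized number of steps per update is at most $\eta/B=O(P^2)$.

A node that satisfies~(I2) receives at most $B$ toggles before it is repaired. Therefore $\psi(u)<3B$ and $|\bag(u)|<6B$ at all times. The bags and thresholds of the $P$ children of a node form a \emph{record} of $O(PB\kappa)=O(L/P)$ bits. The root has a record of its own. We keep all records that differ from the initial one in a hash table, which takes linear space.

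A step is a function of $O(1)$ records and $O(1)$ numbers of $O(\kappa)$ bits. It can thus be performed by a look-up in a table of $2^{O(L/P)}=U^{o(1)}$ entries, shared by all instances. Together with testing the children, a step takes $O(P)$ expected amortized time. This gives the update bound.

\emph{Queries.} A point has $z\ge z_0$ if and only if its priority exceeds $\pi_0=z_02^\kappa$. We \emph{expand} a node $u$ if $\theta(u)>\pi_0$, some leaf of $u$ has its first coordinate in $[a_1,a_2]$, and $u$ is the root or a child of an expanded node. From the bag of the root and the bags of all children of expanded nodes, we collect the copies that lie in the query range and append them to a packed list. By~(I1), all copies in the query range are collected. With table look-ups on records this takes $O(1+f)$ time, where $f$ is the number of expanded nodes.

At most $2\eta$ expanded nodes have a leaf whose first coordinate is outside $[a_1,a_2]$. Each of the others holds more than $2B$ high copies, all of which lie in the query range. On the other hand, a node that holds a low copy in the query range is itself expanded. So at most $fB$ low copies are collected. It follows that $k\ge2B(f-2\eta)-fB$, that is, $f\le4\eta+k/B$. At most $k+fB$ high copies are collected, so the length $N$ of the list satisfies
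\[
N\le k+2fB\le3k+8\eta B .
\]

It remains to output the points that occur in the list an odd number of times. If $N>L^2$, then $N=O(k)$, because $\eta B=O(L)$. In this case we compute the parities one copy at a time in a shared array of $2^{2\kappa}=U^{o(1)}$ bits, and afterwards we reset the bits that were used.

If $N\le L^2$, we sort the list by packed merge sort (cf.~\cite{AH97}). A chunk of $B'=B\lceil\log_2L\rceil$ points has $O(L/P)$ bits. So one table look-up sorts a chunk or merges two sorted chunks, and two sorted lists are merged in constant time per chunk. There are $O(\log L)$ passes, each of which takes $O(1+N/B')$ time. The total is $O(\log L+N/B)=O(h+k)$. A final scan cancels equal pairs, carrying at most one point from each chunk to the next. It takes constant time per chunk and per reported point.
\end{proof}

{\bf Small Sets with Long Coordinates.}
In the second step we replace long $y$-coordinates by short labels. As in~\cite{N11}, monotone labels are given to blocks of consecutive elements, which makes relabeling cheap.

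\begin{lemma}\label{lem:blocks}
For sets of at most $2Z$ points, the queries of Proposition~\ref{prop:narrow} can be answered in $O(h+k)$ time with linear space and $O(P^3)$ expected amortized update time.
\end{lemma}
\begin{proof}
We keep the points in a predecessor structure ordered by $y$ and divide them into blocks of consecutive points. Every block has between $L$ and $4L$ points, except that a sole block may be smaller. A block that becomes too large is halved. A block that becomes too small is merged with a neighbor, and the result is halved if it has more than $3L$ points. Thus there are $O(1/L)$ splits and merges per update, amortized.

Each point has a pointer to its block. The points of a block are stored in a balanced priority search tree~\cite{McC85}, which has $O(\log L)$ update time and answers our queries within the block in $O(\log L+k)$ time. They are also stored in a balanced tree sorted by $z$, with linked leaves.

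We assign increasing integer labels to the blocks by the list labeling algorithm of~\cite{BCD02}. For a list of at most $2Z$ items, it uses labels of $O(\log Z)$ bits, and it spends $O(\log Z)$ amortized time and label changes per insertion or deletion of an item. Each block is represented in the structure of Lemma~\ref{lem:small} by one point, formed by its label and its largest $z$-coordinate. A hash table maps labels to blocks. The first block is set up in constant time.

Apart from splits and merges, an update changes at most one representative. A split or a merge costs $O(L\log L+P^3\log Z)$ amortized time. Since $\log Z=O(\sqrt L)$, the amortized update time is $O(P^3)$.

To answer a query, we find the first and the last point with $y\in[y_1,y_2]$ and query the priority search trees of their blocks. Lemma~\ref{lem:small} gives us those blocks strictly between them that contain a point with $z\ge z_0$. We scan each such block by decreasing $z$ until we pass $z_0$. The total time is $O(\log L+h+k)=O(h+k)$.
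\end{proof}

{\bf Proof of Proposition~\ref{prop:narrow}.}
For each value $z$, let $Y_z$ be the set of $y$-coordinates of the points whose second coordinate is $z$. We keep every non-empty $Y_z$ in a predecessor structure and apply Lemma~\ref{lem:register} to each $Y_z$ separately. For a dyadic interval $I$, let $C(I)$ be the set of points $(y,z)$ such that $y$ is registered in $I$ as an element of $Y_z$. By Lemma~\ref{lem:register}(a), $|C(I)|\le2Z$. We store every non-empty $C(I)$ as in Lemma~\ref{lem:blocks} and reach all these structures through hash tables.

A point belongs to $O(P)$ sets $C(I)$, and an update causes $O(P)$ insertions and deletions in these sets; we perform the deletions first. This gives $O(P)$ words per point and $O(P^4)$ expected amortized update time.

Given a query $[y_1,y_2]\times[z_0,\infty)$, let $I_0$ and $I_1$ be as in~(\ref{eq:halves}), and let $i$ be their order. We ask the same query in $C(I')$ for each of the $O(1)$ dyadic intervals $I'$ that contain $I_0$ or $I_1$ and have an order in $\upo(i)$. Every point returned is part of the answer, so this takes $O(h+k)$ time.

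By~(\ref{eq:halves}) and Lemma~\ref{lem:register}(c), we obtain at least one point for every $z\ge z_0$ such that $Y_z$ meets $[y_1,y_2]$. Using a shared array of $Z$ bits, we keep exactly one point for each such $z$. From this point we walk along the sorted list of $Y_z$ in both directions until we leave $[y_1,y_2]$. The walks report all points of the range in $O(k)$ time. \hfill$\Box$

\end{document}
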